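\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bg}{\boldsymbol{\gamma}}

\title[Skew-shift operators on $\Z^d$]{Green's function estimates and Anderson localization for skew-shift operators on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
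\keywords{Multi-scale analysis, large deviation theorem, skew-shift, semi-algebraic sets, Anderson localization.}

\begin{document}

\begin{abstract}
We study operators on $\ell^2(\Z^d)$ whose potential is an analytic function evaluated along $d$ commuting skew-shifts of $\T^{d+1}$. An example is $\Delta+\lambda\cos 2\pi P(n)$ with $P$ a quadratic polynomial. For every $d$, every non-constant analytic function and large coupling, we prove the large deviation theorem for Green's functions outside a set of frequency matrices of small measure. For every phase and almost every remaining frequency, we obtain Anderson localization and dynamical localization. This extends the theorem of Bourgain, Goldstein and Schlag from $\Z$ to lattices of any dimension. The main new step is a count of the resonances that persist when the frequency is varied.
\end{abstract}

\maketitle

\section{Introduction}

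The two basic examples of analytic deterministic potentials come from shifts and skew-shifts of a torus. For shifts, localization at large coupling is known on lattices of every dimension. It was proved by Bourgain and Goldstein on $\Z$ \cite{BG}, by Bourgain, Goldstein and Schlag on $\Z^2$ \cite{BGS02}, and by Bourgain on $\Z^d$ \cite{Bou07}. See \cite{JLS} for tori of arbitrary dimension, and \cite{CSZ} for a fixed Diophantine frequency when the torus is a circle.

The skew-shift produces pseudo-random sequences such as $\cos(\pi\omega n^2)$. Bourgain, Goldstein and Schlag \cite{BGS01} proved localization for these potentials on $\Z$ at large coupling. Later work treats long range operators and the kicked rotor \cite{Bou02}, skew-shifts of larger tori \cite{SY}, explicit large deviation and transport bounds \cite{Liu,LPW}, and all couplings in a rotor model \cite{SW}. In each of these results on skew-shifts the lattice is one dimensional. To our knowledge, localization has remained open for
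\[
\Delta+\lambda\cos 2\pi P(n)\quad\text{on }\ell^2(\Z^d),\qquad \deg P=2,\quad d\ge2 .
\]

Liu \cite{Liu} developed an induction for Green's functions that accepts any action of $\Z^d$ on a torus, provided a \emph{sublinear bound} holds: a box of side $L$ contains at most $L^{1-\delta}$ resonant sites. For skew-shifts on $\Z$ this follows from Weyl's inequality. On $\Z^d$, equidistribution gives only $L^{d-\delta}$, and in high dimension the sublinear bound can fail for general thin semi-algebraic sets (Remark \ref{rfail}). For shifts, Bourgain \cite{Bou07} avoided this by removing a set of frequencies that depends on the potential. He eliminates the phase and the energy from finitely many resonance conditions. Because the dynamics is a translation, the degree of the resulting set does not depend on the distances between the resonant sites. The $n$th iterate of a skew-shift contains a shear of size $|n|$, so this independence is lost.

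In this paper we prove the large deviation theorem (Theorem \ref{tldt}) and localization (Theorem \ref{tal}) for skew-shift operators on $\Z^d$. The dimension is arbitrary, the potential is any non-constant analytic function, and the hopping may have long range and depend on the phase. Localization holds for every prescribed phase.

The sublinear bound is replaced by Theorem \ref{tcount}. For most frequencies, and for all phases and energies, it gives very few resonances at one of $d+3$ given scales. As in \cite{Bou07}, we expect each new resonance to lower the dimension of the set of possible phases and energies. This fails for resonances that \emph{persist} as the parameters vary, and we count those instead of excluding them. A persistent resonance is tangent to the bad set, and the tangency equations recover the site $n$ from the point of contact, up to a bounded ambiguity. It follows that the persistent resonances form an essentially $d$-dimensional family. About $R^d$ of them lie at distance $R$, and each occurs on a set of frequencies of measure about $R^{-d}$. A refinement of the same count eliminates double resonances.

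This dimension bound is close in spirit to the polynomial Wolff axioms of Katz and Rogers \cite{KR}, although we do not use their result. The multi-scale scheme, based on a matrix-valued Cartan estimate, is that of \cite{BGS02,Bou07,JLS,Liu}. We replace its exhaustions by annuli with a weight of Agmon type.

As in \cite{Bou07}, our set of frequencies depends on the potential, so the result is not arithmetic. The proof uses all entries of the frequency matrix as parameters, and it does not cover polynomial phases of degree three or more.

\section{Main results}

We write $|\cdot|$ for the maximum norm and put $b=d+1$, $p=d(d+1)/2$. Let $\Omega_0\cong[0,1]^p$ be the set of symmetric $d\times d$ matrices with entries in $[0,1]$. Fix $\iota\in\{0,1\}$. For $\omega\in\Omega_0$, $n\in\Z^d$ and $x=(u,y)\in\T^d\times\T=\T^b$, let
\begin{equation}\label{eact}
f^n_\omega x=\bigl(u+\omega n,\ y+n\cdot u+q_\omega(n)\bigr),\qquad
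q_\omega(n)=\frac12\, n\cdot\omega n-\frac{\iota}{2}\sum_{j=1}^d\omega_{jj}n_j .
\end{equation}
This is a measure preserving action of $\Z^d$. For $\iota=1$ its generators are the skew-shifts $(u,y)\mapsto(u+\omega e_j,y+u_j)$, which commute because $\omega$ is symmetric. The choice $\iota=0$ is convenient for quadratic forms.

Let $v$ and $\phi_k$, $k\in\Z^d$, be bounded holomorphic $\Z^b$-periodic functions on a strip $|\Im z|<\rho_0$. Assume that $v$ is real and non-constant on $\T^b$, and that $|\phi_k|\le Ke^{-c_1|k|}$ on the strip, where $c_1>0$. We consider the self-adjoint operator $H=H_\omega(x)$ on $\ell^2(\Z^d)$ given by
\begin{equation}\label{eop}
H(n,n')=v(f^n_\omega x)\delta_{nn'}+\lambda^{-1}\Bigl(\phi_{n-n'}(f^n_\omega x)+\overline{\phi_{n'-n}(f^{n'}_\omega x)}\Bigr).
\end{equation}
For $\Lambda\subset\Z^d$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, and let $G_\Lambda=(H_\Lambda-E)^{-1}$. Put $Q_N=[-N,N]^d\cap\Z^d$. Let $\cR_N$ be the family of subsets of $Q_N$ that are rectangles or differences of two rectangles. It contains the elementary regions of \cite{Liu}.

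\begin{theorem}\label{tldt}
There are $\zeta=\zeta(d)>0$ and $N_0=N_0(d,v,K,c_1,\rho_0)$ with the following property. For every $\eta>0$ there is $\lambda_0$ such that each $\lambda>\lambda_0$ admits a set $\Omega\subset\Omega_0$ with $\Leb(\Omega_0\setminus\Omega)\le\eta$ for which the following holds. If $\omega\in\Omega$, $E\in\R$ and $N\ge N_0$, then for all $x\in\T^b$ outside a set of measure at most $e^{-N^\zeta}$, and all $\Lambda\in\cR_N$,
\[
\|G_\Lambda\|\le e^{\sqrt N},\qquad |G_\Lambda(n,n')|\le e^{-\frac{c_1}{2}|n-n'|}\quad\text{for }|n-n'|\ge N/10 .
\]
\end{theorem}

\begin{theorem}\label{tal}
Let $\lambda$ and $\Omega$ be as in Theorem \ref{tldt}, and fix any $x\in\T^b$. For almost every $\omega\in\Omega$ the following hold.
\begin{enumerate}
\item $H_\omega(x)$ has pure point spectrum, and every eigenfunction satisfies $|\psi(n)|\le C_\psi e^{-c_1|n|/5}$.
\item With some $\vartheta=\vartheta(d)>0$, for all sufficiently large $|n|$ and all $|n'|\le|n|^\vartheta$,
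\[
\sup_{t\in\R}\bigl|e^{-itH_\omega(x)}(n,n')\bigr|\le e^{-|n|^\vartheta}.
\]
\end{enumerate}
\end{theorem}

Both theorems rest on a statement about the dynamics alone. Semi-algebraic sets and their degrees are recalled in Section \ref{ssa}. Put $J=d+3$. Let $X\subset\Omega_0\times[0,1]\times[0,1]^b$, with sections $X_{\omega,E}\subset[0,1]^b$, and let $s_0,\dots,s_J>0$. Define
\[
X^j_{\omega,E}=\bigcup_{|E'-E|\le e^{-s_j}}X_{\omega,E'} .
\]
We say that $X$ is \emph{thin at $\omega$} if, for all $E\in[0,1]$ and $0\le j<J$, the set $X^j_{\omega,E}$ contains no cube of side $e^{-s_{j+1}^2}$.

\begin{theorem}\label{tcount}
There is an integer $\chi=\chi(d)\ge4$ such that the following holds for every integer $R_0$ that is large in terms of $d$. Put $R_j=R_0^{\chi^j}$, and assume that $s_j\ge s_{j+1}^2$ for $0\le j<J$ and $s_J\ge(\log R_J)^2$. Let $X$ be semi-algebraic of degree at most $R_0$. Then there is $\Omega'\subset\Omega_0$ with $\Leb(\Omega')\le R_0^{-1}$ and the following property. If $\omega\notin\Omega'$ and $X$ is thin at $\omega$, then for every $E\in[0,1]$ and $x\in\T^b$ there is $j\in\{1,\dots,J\}$ such that
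\[
\#\{n\in Q_{R_j}:\ f^n_\omega x\in X_{\omega,E}\bmod\Z^b\}\le R_j^{1/4}.
\]
\end{theorem}

\begin{remark}\label{rfail}
It is asked in \cite[Section 1]{Liu} whether the sublinear bound of \cite{BGS02} for shifts has an analogue for $d\ge3$. For $d\ge4$ the direct analogue fails at every frequency, even for quadrics that contain no line segment. Let $\alpha_1,\dots,\alpha_d$ be irrational. By Dirichlet's theorem there are $1\le q_j\le\sqrt N$ with $q_j\alpha_j\equiv t_j\bmod1$ and $0<|t_j|\le N^{-1/2}$. The sites $(k_1q_1,\dots,k_dq_d)$ with $1\le k_j\le\sqrt N$ lie in $Q_N$, and their phases are $(k_1t_1,\dots,k_dt_d)$. One of the ellipsoids $\sum_j x_j^2/t_j^2=r$, $r=1,\dots,dN$, contains at least $cN^{d/2-1}\ge cN$ of these phases.
\end{remark}

Section \ref{sapp} lists consequences of these theorems. Section \ref{ssa} counts persistent resonances, and Section \ref{scount} deduces Theorem \ref{tcount}. Theorems \ref{tldt} and \ref{tal} are proved in Sections \ref{smsa} and \ref{sal}, and the applications in Section \ref{sproofs}.

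\section{Applications}\label{sapp}

\subsection{Quadratic phases}
Let $\Delta$ be the nearest neighbor Laplacian on $\Z^d$.

\begin{corollary}\label{cquad}
Let $v:\T\to\R$ be analytic and non-constant, and let $\eta>0$. For all sufficiently large $\lambda$ there is $\Omega\subset\Omega_0$ with $\Leb(\Omega_0\setminus\Omega)\le\eta$ such that, for every $(u,y)\in\T^b$ and almost every $\omega\in\Omega$, the operator
\[
H=\Delta+\lambda\, v\bigl(\tfrac12 n\cdot\omega n+u\cdot n+y\bigr)\delta_{nn'}
\]
has a complete set of exponentially decaying eigenfunctions. Moreover, for all $q>0$ and all $\psi$ decaying faster than every power,
\[
\sup_{t\in\R}\sum_{n\in\Z^d}|n|^q\,|(e^{-itH}\psi)(n)|^2<\infty .
\]
\end{corollary}

\subsection{The integrated density of states}
Let $\mathcal N$ be the integrated density of states of \eqref{eop}, that is, the distribution function of the spectral measure of $\delta_0$ averaged over $x\in\T^b$.

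\begin{corollary}\label{cids}
Let $\lambda$ and $\Omega$ be as in Theorem \ref{tldt}. If $\omega\in\Omega$ and $|E_1-E_2|$ is sufficiently small, then
\[
|\mathcal N(E_1)-\mathcal N(E_2)|\le\exp\bigl(-\bigl|\log|E_1-E_2|\bigr|^{\zeta/2}\bigr).
\]
\end{corollary}

\section{Semi-algebraic sets and persistent resonances}\label{ssa}

\subsection{Semi-algebraic sets}
A subset of $\R^k$ is semi-algebraic of degree at most $B$ if it is a Boolean combination of sign conditions on $s$ real polynomials of degree at most $e$, with $se\le B$. A map is semi-algebraic if its graph is. We always take $B\ge2$. In this section and the next, the number of variables is bounded in terms of $d$, and $C,c>0$ depend only on $d$. The sizes of the coefficients play no role in the degree.

We use the following standard facts about sets and maps of degree at most $B$.

\begin{lemma}\label{lsa}
\begin{itemize}
\item[(a)] A set defined from such sets by a fixed first order formula, with arbitrary real parameters, has degree at most $B^C$.
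\item[(b)] A set with finite fibers over $\R^k$ is the union of at most $B^C$ graphs of maps of degree at most $B^C$.
\item[(c)] A function $\varphi$ on a cube is $C^1$ outside a closed null set, and on each line it has at most $B^C$ intervals of continuity and monotonicity. Hence, if $|\varphi|\le\epsilon$ on a cube of side at most $1$, then $\int|\nabla\varphi|\le B^C\epsilon$ over that cube.
\item[(d)] If $Y\subset[-R,R]^k$ has dimension less than $k$ and $\epsilon\le1\le R$, then the $\epsilon$-neighborhood of $Y$ has measure at most $(BR)^C\epsilon$. Hence a subset of $[0,1]^k$ that contains no cube of side $\epsilon$ has measure at most $B^C\epsilon$.
\item[(e)] The number of integer points in a bounded set $Y\subset\R^k$ is at most $B^C(1+\sum_\pi\Leb(\pi Y))$, where $\pi$ runs over the coordinate projections to $\R^j$, $1\le j\le k$.
\end{itemize}
\end{lemma}

Parts (a)--(c) are quantifier elimination and cylindrical decomposition in a bounded number of variables \cite[Chapters 5, 11, 14]{BPR}. Part (d) follows from Wongkew's theorem \cite{Won}, and (e) is the upper bound in Davenport's lemma \cite{Dav}.

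The tangency equations will have the following form.

\begin{lemma}\label{lquad}
Let $L\ge1$ and $0<\epsilon\le1$. Let $(\xi,\tau)\in\R^d\times\R$ be a Euclidean unit vector, let $\ell_{ij}\in\R^d$ satisfy $|\ell_{ij}|\le L$, and let $c_{ij}\in\R$ be arbitrary. Let $\cS$ be the set of $n\in[-L,L]^d$ such that
\begin{equation}\label{equad}
|\tau n_in_j+\xi_in_j+\xi_jn_i+\tau\,\ell_{ij}\cdot n+c_{ij}|\le\epsilon,\qquad1\le i,j\le d .
\end{equation}
Then the projection of $\cS$ to each coordinate axis has measure at most $CL^2\epsilon^{1/b}$.
\end{lemma}

\begin{proof}
Suppose first that $|\tau|\le c/L$ with $c$ small, so that $\xi$ has Euclidean norm at least $1/2$. If $h$ is the difference of two points of $\cS$, then
\[
|\xi_ih_j+\xi_jh_i|\le2\epsilon+C|\tau|L|h| .
\]
In Euclidean norms, $\sum_{i,j}(\xi_ih_j+\xi_jh_i)^2\ge2\|\xi\|^2\|h\|^2$. Hence $|h|\le C\epsilon$.

Now let $|\tau|>c/L$ and $\cS\ne\emptyset$. Then $|c_{ij}/\tau|\le CL^2$. Fix $i$ and divide \eqref{equad} by $\tau$. This expresses each $n_in_j$ approximately as an affine function of $n$. Thus there is a $b\times b$ matrix $M$ with $\|M\|\le CL^2$ such that
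\[
|(n_i-M)(1,n)^T|\le CL\epsilon\qquad\text{for all }n\in\cS .
\]
The least singular value of $n_i-M$ is at most $CL\epsilon$, so $|\det(n_i-M)|\le CL^{2d+1}\epsilon$. The determinant is a monic polynomial of degree $b$ in $n_i$. Therefore $n_i$ lies within $CL^2\epsilon^{1/b}$ of one of its $b$ roots.
\end{proof}

\subsection{Persistent resonances}\label{spers}
For a \emph{real} vector $\gamma=(n,m,l)\in\R^d\times\R^d\times\R$ and $x=(u,y)\in[0,1]^b$, put
\[
F_\gamma(\omega,x)=\bigl(u+\omega n-m,\ y+n\cdot u+q_\omega(n)-l\bigr)\in\R^b .
\]
For $Y\subset[0,1]^b$, we have $f^n_\omega x\in Y\bmod\Z^b$ exactly when $F_\gamma(\omega,x)\in Y$ for some integer $\gamma=(n,m,l)$. In that case $|\omega n-m|\le1$.

Let $0\le r\le d+2$, and write the points of $\mathsf T=\Omega_0\times[0,1]^r$ as $t=(\omega,\theta)$. Suppose we are given two semi-algebraic objects of degree at most $B$:
\begin{itemize}
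\item a map $x:\mathsf T\to[0,1]^b$;
\item a family of nonempty compact sets $\Sigma_t\subset[0,1]^b$, $t\in\mathsf T$, each of dimension at most $d$.
\end{itemize}
Let $0<\rho<1$, and let $C_0=C_0(d)$ be a large constant, fixed in the next lemma. We call $\gamma$ \emph{persistent} if
\begin{equation}\label{enear}
\dist\bigl(F_\gamma(\omega,x(t)),\Sigma_t\bigr)\le\rho^{C_0}
\end{equation}
for all $t$ in some cube of side $\rho$ contained in $\mathsf T$. The set $\cD$ of persistent $\gamma$ has degree at most $B^C$. By Lemma \ref{lsa}(d),
\begin{equation}\label{enonp}
\Leb\{t:\eqref{enear}\text{ holds}\}\le B^C\rho\qquad\text{for }\gamma\notin\cD .
\end{equation}
Put $\cD_R=\{\gamma\in\cD:|n|\le R\}$. For $R\ge1$, its points satisfy $|m|\le CR$ and $|l|\le CR^2$.

\begin{lemma}\label{lkey}
If $C_0$ is large enough, $R\ge1$ and $\rho\le(BR)^{-C_0}$, then $\Leb(\pi\cD_R)\le\rho$ for every coordinate projection $\pi:\R^{2d+1}\to\R^{d+1}$.
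\end{lemma}

\begin{proof}
Put $\epsilon=\rho^{C_0}$ and $L=\rho^{-p-r-1}$. The constants $C$ below do not depend on $C_0$.

{\bf Step 1: the contact elements.}
Let $g(t,z)$ be the Euclidean distance from $z\in\R^b$ to $\Sigma_t$. Let $\mathcal O$ be the set of interior points $(t,z)$ of $\mathsf T\times\R^b$ near which $g$ is positive and $C^1$. This set is open, has full measure, and has degree at most $B^C$.

At $(t,z)\in\mathcal O$, the vector $\nu=\nabla_zg$ has unit length, and $z^*=z-g(t,z)\nu$ is the unique nearest point of $\Sigma_t$. Put $\nu'=\nabla_\omega g$. We claim that for each $t$ the set
\[
\cC_t=\{(z^*,\nu,\nu'):(t,z)\in\mathcal O\}
\]
has dimension at most $d$. For small $s>0$, let $z'=z-s\nu$. Then $(t,z')\in\mathcal O$, and $z'$ has the same $z^*$ and $\nu$ as $z$. Moreover $g(t',z)\le g(t',z')+s$ for all $t'$, with equality at $t'=t$. Hence $z'$ also has the same $\nu'$. Every fiber of the semi-algebraic map $z\mapsto(z^*,\nu,\nu')$ thus contains a segment, which proves the claim.

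{\bf Step 2: tangency determines $n$.}
Let $\mathsf T'$ be the set of $t$ at which $x$ is differentiable and $|\nabla_\omega x|\le L$. By Lemma \ref{lsa}(c), $\Leb(\mathsf T\setminus\mathsf T')\le B^C/L$. Fix $t\in\mathsf T'$ and $(z^*,\nu,\nu')\in\cC_t$, and consider the inequality
\begin{equation}\label{etan}
\bigl|\nu'+\nabla_\omega\bigl[\nu\cdot F_\gamma(\omega,x(t))\bigr]\bigr|\le\sqrt\epsilon ,
\end{equation}
in which $\nu$ is held fixed under the differentiation. It involves $\gamma$ only through $n$.

Write $x(t)=(u,y)$ and $\nu=(\xi,\tau)$. The derivative $\partial$ in the direction of the symmetric matrix $e_ie_j^T+e_je_i^T$ satisfies
\[
\partial[\nu\cdot F_\gamma]=\tau n_in_j+\xi_in_j+\xi_jn_i+\tau(n\cdot\partial u-\iota\delta_{ij}n_i)+\nu\cdot\partial x .
\]
So Lemma \ref{lquad} applies. The solutions of \eqref{etan} with $|n|\le R$ form a set whose projection to each axis has measure at most
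\[
\epsilon_1:=CL^2\epsilon^{1/(2b)} .
\]
Each solution is therefore within $\epsilon_1$ of a point $n^*$ whose coordinates are boundary points of these projections. There are finitely many such $n^*$ for each element of $\cC_t$.

For fixed $t$, the vector $\gamma$ is a polynomial function of the pair $(z,n)$, where $z=F_\gamma(\omega,x(t))$. This function is $CR$-Lipschitz on $|n|\le R$. Let $Y_t$ be the set of $\gamma$ corresponding to the pairs $(z^*,n^*)$. By Step 1 and Lemma \ref{lsa}(a), the sets $Y_t$ form a semi-algebraic family of degree at most $B^C$, and $\dim Y_t\le d$. They lie in a cube of side $CR^2$.

{\bf Step 3: a persistent vector is often near $Y_t$.}
Let $\gamma\in\cD_R$, and let $\mathsf Q$ be a cube of side $\rho$ on which \eqref{enear} holds. By Fubini's theorem, there is $e\in\R^b$ with $|e|\le\epsilon$ such that $z(t)=F_\gamma(\omega,x(t))+e$ satisfies $(t,z(t))\in\mathcal O$ for almost every $t$.

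The function $\varphi(t)=g(t,z(t))$ has degree at most $B^C$, and $0\le\varphi\le C\epsilon$ on $\mathsf Q$. By Lemma \ref{lsa}(c), $|\nabla_\omega\varphi|\le\sqrt\epsilon$ on $\mathsf Q$ outside a set of measure $B^C\sqrt\epsilon$. For large $C_0$,
\[
B^C\sqrt\epsilon+B^C/L\le\tfrac12\rho^{p+r}.
\]
Hence on at least half of $\mathsf Q$ we have $t\in\mathsf T'$, and the chain rule gives \eqref{etan} for the contact element at $(t,z(t))$. For these $t$ we also have $|F_\gamma(\omega,x(t))-z^*|\le C\epsilon$. Thus $\dist(\gamma,Y_t)\le CR\epsilon_1$.

By Lemma \ref{lsa}(d), the $CR\epsilon_1$-neighborhood of $\pi Y_t$ in $\R^{d+1}$ has measure at most $(BR)^C\epsilon_1$. Every point of $\pi\cD_R$ lies in this neighborhood for a set of $t$ of measure at least $\frac12\rho^{p+r}$. Fubini's theorem gives
\[
\Leb(\pi\cD_R)\le2\rho^{-p-r}(BR)^C\epsilon_1\le(BR)^CL^3\rho^{C_0/(2b)} .
\]
The right side is at most $\rho$ when $C_0$ is large.
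\end{proof}

\begin{lemma}\label{lmoment}
Let $R\ge1$ and $\rho\le(BR)^{-C_0}$. Let $\Gamma$ be the set of integer points of $\cD$ with $R/2<|n|\le R$.
\begin{itemize}
\item[(i)] We have
\[
\int_{\Omega_0}\#\{n:\ (n,m,l)\in\Gamma\text{ and }|\omega n-m|\le1\text{ for some }m,l\}\,d\omega\le B^C .
\]
\item[(ii)] If the map $x$ is constant and $R\ge4$, then
\[
\Leb\{\omega:\ F_\gamma(\omega,x)\in[0,1]^b\text{ for some }\gamma\in\Gamma\}\le B^C/R .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $(n,m,l)\in\Gamma$, and choose $j$ with $|n_j|=|n|$. Freeze the entries of $\omega$ outside row and column $j$. For $i\ne j$, the condition $|(\omega n-m)_i|\le1$ confines $\omega_{ij}$ to an interval of length $C/R$. Given these entries, the condition for $i=j$ confines $\omega_{jj}$ to an interval of length $C/R$. In case (ii), the condition on the last coordinate of $F_\gamma$ confines $\omega_{jj}$ to an interval of length $C/R^2$. Hence
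\begin{equation}\label{eweight}
\Leb\{\omega:|\omega n-m|\le1\}\le CR^{-d},\qquad
\Leb\{\omega:F_\gamma(\omega,x)\in[0,1]^b\}\le CR^{-d-1},
\end{equation}
the second bound being for case (ii).

Let $\cD'$ be the projection of $\cD_R$ to the variables $(n,m)$. Its coordinate projections of dimension at most $d$ have measure at most $CR^d$. By Lemma \ref{lkey}, those of larger dimension have measure at most $C\rho R^{d}\le C$. So $\cD'$ has at most $B^CR^d$ integer points, by Lemma \ref{lsa}(e). With \eqref{eweight} this proves (i).

Let $\cD''\subset\cD'$ consist of the points over which $\cD_R$ contains an interval of length $1$ in the variable $l$. Apply Lemma \ref{lkey} to projections that retain $l$. It shows that every $d$-dimensional coordinate projection of $\cD''$ has measure at most $\rho$. Hence $\cD''$ has at most $B^CR^{d-1}$ integer points. By the first bound in \eqref{eweight}, they contribute at most $B^C/R$ to (ii). Over each other integer point of $\cD'$ lie at most $B^C$ points of $\Gamma$. By the second bound in \eqref{eweight}, these also contribute at most $B^C/R$.
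\end{proof}

\section{Proof of Theorem \ref{tcount}}\label{scount}

The set of $\omega$ at which $X$ is thin has degree at most $R_0^C$. We delete from $X$ the part over all other $\omega$. Now $X$ is thin at every $\omega$ and has degree at most $R_0^C$. The constants $C$ below do not depend on $\chi$.

Write $w=(E,x)\in[0,1]^{J-1}$. For $\gamma\in\Z^{2d+1}$, let
\[
U_\gamma=\{(\omega,w):F_\gamma(\omega,x)\in X_{\omega,E}\}.
\]
We consider tuples $\bg=(\gamma_1,\dots,\gamma_j)$, $0\le j\le J$, such that each $U_{\gamma_i}$ is nonempty and the $n$-component of $\gamma_i$ lies in $Q_{R_i}$. There are at most $R_j^C$ tuples of length $j$. Put $Z_{\bg}=\bigcap_iU_{\gamma_i}$, which is the whole space when $j=0$. Its degree is at most $R_0^C$.

Call a tuple of length $j$ \emph{small} if each projection of $Z_{\bg}$ to $\omega$ together with $J-j$ of the coordinates of $w$ has measure at most $e^{-2s_j}$. The empty tuple is small, since $w$ has only $J-1$ coordinates.

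\begin{lemma}\label{lstep}
Let $\bg$ be a small tuple of length $j<J$. There is a set $\cD_{\bg}\subset\Z^{2d+1}$ with the following properties.
\begin{itemize}
\item[(i)] If $\gamma=(n,m,l)\notin\cD_{\bg}$, $n\in Q_{R_{j+1}}$ and $U_\gamma\neq\emptyset$, then $(\bg,\gamma)$ is small.
\item[(ii)] Let $h_{\bg}(\omega)$ be the number of $n\in Q_{R_{j+1}}$ such that $|\omega n-m|\le1$ for some $(n,m,l)\in\cD_{\bg}$. Then $\int_{\Omega_0} h_{\bg}\le R_0^C\log R_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $r=J-j-1$ of the coordinates of $w$, call them $\theta$, and put $t=(\omega,\theta)$. Let $Z_t\subset[0,1]^{J-1}$ be the set of $w$ with these coordinates equal to $\theta$ and $(\omega,w)\in Z_{\bg}$. Since $\bg$ is small, there is an exceptional set of $t$, of measure at most $Je^{-s_j}$, outside which the projection of $Z_t$ to every axis has measure at most $e^{-s_j}$.

Consider the points all of whose coordinates are boundary points of these projections. There are finitely many for each $t$. By Lemma \ref{lsa}(b), they are covered by at most $R_0^C$ maps
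\[
w_i(t)=(E_i(t),x_i(t))\in[0,1]^{J-1}
\]
of degree at most $R_0^C$. We extend these maps by zero to all $t$. For non-exceptional $t$, every point of $Z_t$ is within $e^{-s_j}$ of some $w_i(t)$.

For each $i$, apply Section \ref{spers} with
\[
x(t)=x_i(t),\qquad\Sigma_t=\partial X^j_{\omega,E_i(t)}\cup\{0\},\qquad B=R_0^C,\qquad\rho=e^{-3s_{j+1}} .
\]
Let $\cD_{\bg}$ be the set of integer vectors that are persistent for some choice of $\theta$ and $i$. Since $s_{j+1}\ge(\log R_J)^2$, we have $\rho\le(2BR_J)^{-C_0}$. Summing Lemma \ref{lmoment}(i) over the dyadic values of $R$ and over the choices of $\theta$ and $i$, and adding $1$ for $n=0$, gives (ii).

For (i), let $(\omega,w)\in Z_{\bg}\cap U_\gamma$ with $t$ non-exceptional. Choose $i$ with $|w-w_i(t)|\le e^{-s_j}$. Then $F_\gamma(\omega,x)\in X^j_{\omega,E_i(t)}$. By thinness, this point is within $e^{-s_{j+1}^2}$ of $\Sigma_t$. Therefore
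\[
\dist\bigl(F_\gamma(\omega,x_i(t)),\Sigma_t\bigr)\le e^{-s_{j+1}^2}+CR_{j+1}e^{-s_j}\le\rho^{C_0}.
\]
Since $\gamma$ is not persistent, \eqref{enonp} shows that the projection of $Z_{\bg}\cap U_\gamma$ to $t$ has measure at most
\[
Je^{-s_j}+R_0^C\rho\le e^{-2s_{j+1}} .
\]
This holds for every choice of $\theta$, so $(\bg,\gamma)$ is small.
\end{proof}

Let $\Omega'$ be the union of the following sets:
\begin{itemize}
\item the sets $\{h_{\bg}>R_{j+1}^{1/4}\}$, for all small tuples $\bg$ of length $j<J$;
\item the projections of $Z_{\bg}$ to $\omega$, for all small tuples $\bg$ of length $J$.
\end{itemize}
By Markov's inequality and $R_{j+1}=R_j^\chi$,
\[
\Leb(\Omega')\le\sum_{j<J}R_j^CR_{j+1}^{-1/4}\log R_{j+1}+R_J^Ce^{-2s_J}\le R_0^{-1},
\]
provided that $\chi$, and then $R_0$, are large.

Let $\omega\notin\Omega'$ and $w=(E,x)$. Choose a small tuple $\bg$ of maximal length $j$ with $(\omega,w)\in Z_{\bg}$. Then $j<J$. Suppose that $n\in Q_{R_{j+1}}$ and $f^n_\omega x\in X_{\omega,E}\bmod\Z^b$. Then $(\omega,w)\in U_\gamma$ for some integer $\gamma=(n,m,l)$, and $|\omega n-m|\le1$. By maximality, $(\bg,\gamma)$ is not small, so $\gamma\in\cD_{\bg}$. The number of such $n$ is therefore at most $h_{\bg}(\omega)\le R_{j+1}^{1/4}$. \qed

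\section{Multi-scale analysis}\label{smsa}

After dividing $H$ by a constant that is at least $1$ and adding a constant, we may assume that $\frac13\le v\le\frac23$ on $\T^b$. For large $\lambda$, the second term in \eqref{eop} has norm at most $\frac16$, and $|H(n,n')|\le e^{-c_1|n-n'|}$ for $n\ne n'$. If $E\notin[0,1]$, the estimates of Theorem \ref{tldt} hold for all $x$ by a Neumann series. So we take $E\in[0,1]$.

From now on, exponents in expressions such as $N^C$ depend only on $d$. Other constants, and the meaning of ``large'', may depend on $d,v,K,c_1,\rho_0$, but not on $\lambda,\omega,E,x$.

\subsection{Resolvent identities}
Put
\[
c_N=c_1\Bigl(\frac12+\frac1{\log N}\Bigr),
\]
so that $c_N\le\frac34c_1$ for large $N$. A finite set $\Lambda$ is \emph{$N$-good with constant $A$} if
\[
\|G_\Lambda\|\le Ae^{\sqrt N},\qquad|G_\Lambda(n,n')|\le Ae^{-c_N|n-n'|}\quad\text{for }|n-n'|\ge N/10 .
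\]
The phase $x$ is $N$-good with constant $A$ if every $\Lambda\in\cR_N$ is. We omit the constant when $A=1$. By covariance, if $\Lambda$ is a rectangle or a difference of two rectangles and $f^n_\omega x$ is $M$-good, then $\Lambda\cap(n+Q_M)$ is $M$-good at $x$.

\begin{lemma}\label{lpert}
Let $N$ be large, $\Lambda\subset Q_N$ and $\frac14\le A\le1$. If $\Lambda$ is $N$-good with constant $A$, then it is $N$-good with constant $2A$ after any perturbation of $H_\Lambda-E$ of norm at most $e^{-3c_1N}$.
\end{lemma}

\begin{proof}
The inverse changes in norm by at most $2e^{2\sqrt N-3c_1N}\le\frac14e^{-2c_1N}$.
\end{proof}

\begin{lemma}\label{lpois}
Let $M$ be large and $W\subset\Lambda\subset\Z^d$. Suppose that $W$ lies in a translate of $Q_M$ and is $M$-good with constant $2$. If $n\in W$ and $\dist(n,\Lambda\setminus W)\ge M/2$, then every polynomially bounded $\psi$ on $\Lambda$ satisfies
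\[
|\psi(n)|\le2e^{\sqrt M}\|(H_\Lambda-E)\psi\|_{\ell^2(W)}+e^{2\sqrt M}\sum_{k\in\Lambda\setminus W}e^{-c_M|k-n|}|\psi(k)| .
\]
\end{lemma}

\begin{proof}
We have
\[
\psi(n)=\sum_{k'\in W}G_W(n,k')\Bigl[((H_\Lambda-E)\psi)(k')-\sum_{k\in\Lambda\setminus W}H(k',k)\psi(k)\Bigr].
\]
If $|k'-n|<M/10$, then $|k-k'|\ge\frac45|k-n|$, and we use the norm bound on $G_W$. Otherwise we use its decay and the triangle inequality. In both cases $|G_W(n,k')H(k',k)|\le2e^{\sqrt M-c_M|k-n|}$. Now sum over $k'$.
\end{proof}

The next lemma needs no assumption on the shape of $\Lambda$.

\begin{lemma}\label{lpaste}
Let $N$ be large, $(\log N)^3\le M_1\le\sqrt N$ and $\cB\subset\Lambda\subset Q_N$. Suppose that for every $n\in\Lambda\setminus\cB$ there is $M\in[(\log N)^3,M_1]$ such that $\Lambda\cap(n+Q_M)$ is $M$-good with constant $2$.
\begin{itemize}
\item[(i)] If $\psi\in\ell^2(\Lambda)$ vanishes on $\cB$, then $\|\psi\|\le e^{2\sqrt{M_1}}\|(H_\Lambda-E)\psi\|$.
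\item[(ii)] If $\#\cB\le N^{1/4}$ and $\|G_\Lambda\|\le\frac14e^{\sqrt N}$, then $\Lambda$ is $N$-good with constant $\frac14$.
\end{itemize}
In particular, if $\cB=\emptyset$, then $\Lambda$ is $N$-good with constant $\frac14$.
\end{lemma}

\begin{proof}
(i) Let $\psi\ne0$, and apply Lemma \ref{lpois} at a point where $|\psi|$ is maximal. This gives
\[
\|\psi\|_\infty\le2e^{\sqrt{M_1}}\|(H_\Lambda-E)\psi\|+\tfrac12\|\psi\|_\infty .
\]
The claim follows, since $4(2N+1)^{d/2}\le e^{\sqrt{M_1}}$.

(ii) Fix $n'\in\Lambda$ and let $\psi=G_\Lambda\delta_{n'}$. Put $\kappa=c_1/(4\log N)$ and $L=\lceil N^{3/5}\rceil$. Note that $c_M\ge c_N+4\kappa$ for $M\le\sqrt N$. Join two sites of $\Z^d$ by an edge if their distance is $1$, and let $\cB^+=\{k\in\Z^d:\dist(k,\cB)\le L\}$.

Give length $0$ to the edges with both ends in $\cB^+$, and length $1$ to all other edges. Let $\varphi(k)$ be the least length of a path from $n'$ to $k$. The projection of $\cB^+$ to each axis has at most $(2L+1)N^{1/4}$ points. Hence
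\begin{equation}\label{ephi}
|k-n'|-N^{9/10}\le\varphi(k)\le|k-n'| .
\end{equation}
Define
\[
\Phi(k)=(c_N+\kappa)\varphi(k)+\kappa\min\{\dist(k,\cB),L\}.
\]
This function is Lipschitz with constant $c_N+2\kappa\le c_1$. Let $\cM$ be the maximum of $e^{\Phi}|\psi|$ on $\Lambda$, attained at $n$.

{\bf Case 1: $n\notin\cB$.} We apply Lemma \ref{lpois}. Its first term vanishes unless $|n-n'|\le M$, so
\[
\cM\le2e^{\sqrt M+c_1M+\kappa L}+e^{2\sqrt M}(2N+1)^de^{-2\kappa M}\cM .
\]
The coefficient of $\cM$ on the right is at most $\frac12$, because $M\ge(\log N)^3$. Thus $\cM\le e^{N^{9/10}}$.

{\bf Case 2: $n\in\cB$.} Let $\cC$ be the connected component of $\cB^+$ containing $n$. The function $\varphi$ is constant on $\cC$. At each site of $\cC$ adjacent to the complement of $\cC$, we have $\Phi=\Phi(n)+\kappa L$. If exactly one of $k,k'$ lies in $\cC$, then a path of $|k-k'|$ edges between them passes through such a site. Therefore
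\[
|H(k,k')\psi(k')|\le e^{-c_1|k-k'|-\Phi(k')}\cM\le e^{-\Phi(n)-\kappa L}\cM .
\]
From $(H_\Lambda-E)1_\cC\psi=1_\cC\delta_{n'}+[H_\Lambda,1_\cC]\psi$ we obtain
\[
|\psi(n)|\le e^{\sqrt N}\Bigl(1_\cC(n')+(2N+1)^{2d}e^{-\Phi(n)-\kappa L}\cM\Bigr).
\]
If $n'\in\cC$, then $\Phi(n)=0$. Since $\kappa L$ is much larger than $\sqrt N$, it follows that $\cM\le2e^{\sqrt N}$.

In both cases $\cM\le e^{N^{9/10}}$. By \eqref{ephi}, for $|k-n'|\ge N/10$,
\[
|\psi(k)|\le e^{(1+c_1)N^{9/10}-(c_N+\kappa)|k-n'|}\le\tfrac14e^{-c_N|k-n'|}.\qedhere
\]
\end{proof}

\subsection{Cartan's estimate}
We use the following special case of \cite[Lemma 5.1]{Liu}. Earlier versions appear in \cite{BGS02,Bou05,Bou07,JLS}.

\begin{lemma}\label{lcartan}
Let $T(x)$ be a square matrix function that is holomorphic near $\{x\in\C^b:|\Re x|,|\Im x|\le\delta\}$ and has norm at most $B_1$ on this set. Let $B_1,B_2,B_3,m\ge1$, and assume the following.
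\begin{itemize}
\item[(i)] There is a set $V$ of at most $m$ indices such that, for all $x\in[-\delta,\delta]^b$, the matrix obtained from $T(x)$ by deleting the rows and columns in $V$ has an inverse of norm at most $B_2$.
\item[(ii)] $\Leb\{x\in[-\delta,\delta]^b:\|T(x)^{-1}\|\ge B_3\}\le\bigl(10^{-3}b^{-1}\delta(1+B_1)^{-1}(1+B_2)^{-1}\bigr)^b$.
\end{itemize}
Then, for $0<\epsilon\le(1+B_1+B_2)^{-10m}$, the set of $x\in[-\delta/2,\delta/2]^b$ with $\|T(x)^{-1}\|\ge\epsilon^{-1}$ has measure at most
\[
C\delta^b\exp\Bigl(-c\Bigl(\frac{\log\epsilon^{-1}}{m\log(B_1+B_2+B_3)}\Bigr)^{1/b}\Bigr),
\]
where $C,c>0$ depend only on $b$.
\end{lemma}

\subsection{Proof of Theorem \ref{tldt}}\label{sldt}
Put $\alpha=\frac12\chi^{-J}$ and $\zeta=\alpha/(10b)$. We say that $\omega$ has property $P(N)$ if, for every $E\in[0,1]$, the set of $x$ that are not $N$-good has measure at most $e^{-N^\zeta}$. It suffices to prove $P(N)$ for all $N\ge N_0$ and all $\omega$ in a suitable set $\Omega$.

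{\bf Step 1: initial scales.}
Since $v$ is analytic and non-constant, the \L ojasiewicz inequality gives
\[
\Leb\{x:|v(x)-E|<\epsilon\}\le C\epsilon^c
\]
uniformly in $E$ \cite[Lemma 11.4]{GS}. So there is $N_0$ such that, for $N\ge N_0$ and $x$ outside a set of measure $e^{-N^\zeta}$, we have $|v(f^n_\omega x)-E|\ge2e^{-\sqrt N}$ for all $n\in Q_N$. Let $N_*$ be any power of $2$. If $\lambda$ is large in terms of $N_*$, a Neumann series then gives $P(N)$ for all $\omega$ and all $N_0\le N<N_*$.

{\bf Step 2: the set of frequencies.}
For each power of two $N\ge N_*$, put
\[
R_0=\lfloor N^\alpha\rfloor,\qquad R_j=R_0^{\chi^j},\qquad N_1=\lfloor N^\beta\rfloor,\qquad s_0=N_1,\qquad s_{j+1}=s_j^{\zeta/5}.
\]
Here $\beta=\beta(d)>0$ is small, and in particular $N_1^3\le R_0^\zeta$. Note that $R_J\le\sqrt N$, and that each of these scales is at least a fixed positive power of $N$.

We truncate the Fourier series of $v$ and the $\phi_k$, and then the Taylor series of the exponentials. This gives a Hermitian matrix $\tilde H(\omega,x)$ whose entries are polynomials of degree at most $N_1^C$, and which is within $e^{-3c_1N_1}$ of $H_{Q_{N_1}}$ on $\Omega_0\times[0,1]^b$. Let $X$ be the set of $(\omega,E,x)$ at which some $\Lambda\in\cR_{N_1}$ fails to be $N_1$-good with constant $\frac12$ for $\tilde H$.

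There are at most $N_1^C$ sets $\Lambda$. The norm bound is expressed by the signs of the coefficients of the characteristic polynomial of $(\tilde H_\Lambda-E)^2-4e^{-2\sqrt{N_1}}$, and the bounds on the entries by Cramer's rule. Hence $X$ has degree at most $N_1^C$, which is at most $R_0$ for small $\beta$. By Lemma \ref{lpert},
\begin{equation}\label{esand}
x\text{ is }N_1\text{-good with constant }\tfrac14\ \Longrightarrow\ x\notin X_{\omega,E}\ \Longrightarrow\ x\text{ is }N_1\text{-good}.
\end{equation}

Let $\Omega'_N$ be the set given by Theorem \ref{tcount} for this $X$, and let $\Omega=\Omega_0\setminus\bigcup_N\Omega'_N$. We take $N_*$ so large that $\sum_N\lfloor N^\alpha\rfloor^{-1}\le\eta$, where the sum is over powers of two $N\ge N_*$. We also require that $\sqrt{s_J}\ge N_0+1$ and that the estimates below hold for all these $N$.

Fix $\omega\in\Omega$, and assume that $P(M)$ holds for $N_0\le M<N$. We prove $P(N')$ for $N\le N'<2N$.

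{\bf Step 3: $X$ is thin at $\omega$.}
Fix $E$ and $j<J$, and put $M=\lfloor\sqrt{s_j}\rfloor$. Suppose that $f^n_\omega x$ is $M$-good at $E$ for all $n\in Q_{N_1}$. By Lemma \ref{lpert}, these phases are $M$-good with constant $2$ at every $E'$ with $|E'-E|\le e^{-s_j}$. By Lemma \ref{lpaste}, $x$ is $N_1$-good with constant $\frac14$ at $E'$. So $x\notin X^j_{\omega,E}$, by \eqref{esand}. Property $P(M)$ now gives
\[
\Leb(X^j_{\omega,E})\le(2N_1+1)^de^{-M^\zeta}<e^{-bs_{j+1}^2},
\]
which implies thinness. Theorem \ref{tcount} and \eqref{esand} show that, for every $E$ and $x$, there is $M\in\{R_1,\dots,R_J\}$ with
\begin{equation}\label{efew}
\#\{n\in Q_M:\ f^n_\omega x\text{ is not }N_1\text{-good}\}\le M^{1/4}.
\end{equation}

{\bf Step 4: most phases are good at one of the scales $R_j$.}
Fix $E$ and put $\delta=e^{-N_1^2}$. Cover $\T^b$ by $C\delta^{-b}$ cubes $x_0+[-\delta/2,\delta/2]^b$. Given such a cube, let $M$ and $\cB$ be the scale and the set in \eqref{efew} for its center $x_0$. For real $x$ with $|x-x_0|\le\delta$ and $n\in Q_M\setminus\cB$, the phase $f^n_\omega x$ is $N_1$-good with constant $2$. This follows from Lemma \ref{lpert}, because the restriction of $H$ to $Q_{2M}$ changes in norm by at most $M^C\delta$.

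Let $\Lambda\in\cR_M$. We apply Lemma \ref{lcartan} to $T(x)=(H_\Lambda(x)-E)^2$, with $V=\cB\cap\Lambda$ and $m=M^{1/4}$. The matrix $T$ extends holomorphically to the complex cube around $x_0$, with $B_1=C$. For real $x$ we have $\langle T\psi,\psi\rangle=\|(H_\Lambda-E)\psi\|^2$. So Lemma \ref{lpaste}(i) gives hypothesis (i) with $B_2=e^{4\sqrt{N_1}}$.

Next, $P(R_0)$ and Lemma \ref{lpaste}(i), with no exceptional sites, show that $\|T^{-1}\|<B_3:=e^{5\sqrt{R_0}}$ outside a set of measure $(2M+1)^de^{-R_0^\zeta}$. Since $R_0^\zeta\ge N_1^3$, this gives hypothesis (ii).

Take $\epsilon=e^{-\sqrt M}$. As $N_1\le R_0\le M^{1/4}$, this choice is allowed, and
\[
\frac{\log\epsilon^{-1}}{m\log(B_1+B_2+B_3)}\ge\frac16M^{1/8}.
\]
Thus $\|G_\Lambda\|\le e^{\sqrt M/2}$ on the cube, outside a set of measure $C\delta^b\exp(-cM^{1/(8b)})$. Whenever this bound holds, $\Lambda$ is $M$-good by Lemma \ref{lpaste}(ii).

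Summing over $\Lambda$ and over the cubes, we obtain a set $X'\subset\T^b$ with
\[
\Leb(X')\le\exp\bigl(-R_1^{1/(9b)}\bigr)
\]
such that every $x\notin X'$ is $R_j$-good for some $1\le j\le J$.

{\bf Step 5: conclusion.}
Let $N\le N'<2N$. If $f^n_\omega x\notin X'$ for all $n\in Q_{N'}$, then $x$ is $N'$-good by Lemma \ref{lpaste}. Since $R_1\ge N^\alpha$, the remaining $x$ have measure at most
\[
(4N+1)^d\exp\bigl(-N^{\alpha/(9b)}\bigr)\le e^{-(2N)^\zeta}.
\]
This proves $P(N')$ and completes the induction. \qed

\section{Proof of Theorem \ref{tal}}\label{sal}

Fix the phase $x\in[0,1]^b$. We keep the notation of Section \ref{sldt}, with $N\ge N_*$ a power of two.

\begin{lemma}\label{ldouble}
There is an integer $D=D(d)$ with the following property. For almost every $\omega\in\Omega$, all sufficiently large powers of two $N$, and every $E\in[0,1]$, at least one of the following holds:
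\begin{itemize}
\item[(I)] the cube $Q_{R_j}$ is $R_j$-good at $x$ for some $1\le j\le J$;
\item[(II)] $f^n_\omega x$ is $N_1$-good for all $n$ with $N^D<|n|\le N^{2D}$.
\end{itemize}
\end{lemma}

\begin{proof}
Delete from $X$ the part over the frequencies at which it is not thin. By Step 3 above, this changes nothing over $\Omega$. For $1\le j\le J$, approximate $H_{Q_{R_j}}$ at the phase $x$, to within $e^{-N}$, by a Hermitian matrix whose entries are polynomials in $\omega$ of degree at most $N^C$. By Lemma \ref{lsa}(b), the eigenvalues of these matrices are covered by at most $N^C$ functions $E_i:\Omega_0\to[0,1]$ of degree at most $N^C$.

For each $i$, apply Section \ref{spers} with $r=0$, the constant map $x$, and
\[
\Sigma_\omega=\partial X^0_{\omega,E_i(\omega)}\cup\{0\},\qquad B=N^C,\qquad\rho=e^{-3s_1}.
\]
By thinness, $F_\gamma(\omega,x)\in X^0_{\omega,E_i(\omega)}$ implies \eqref{enear}. Let $\Omega''_N$ be the set of $\omega$ such that
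\[
f^n_\omega x\in X^0_{\omega,E_i(\omega)}\bmod\Z^b\quad\text{for some $i$ and some }N^D<|n|\le N^{2D}.
\]
We use Lemma \ref{lmoment}(ii) on dyadic shells for the persistent integer vectors, and \eqref{enonp} for the others. This gives
\[
\Leb(\Omega''_N)\le N^{C-D}+N^{CD}\rho\le N^{-1},
\]
if $D$, and then $N$, are large. By the Borel--Cantelli lemma, almost every $\omega$ lies in only finitely many $\Omega''_N$.

Let $\omega\in\Omega\setminus\Omega''_N$, and suppose that (I) fails at $E$. Take $M=R_j$ as in \eqref{efew}. By Lemma \ref{lpaste}(ii), $E$ lies within $4e^{-\sqrt M}$ of the spectrum of $H_{Q_M}$. Hence, for some $i$,
\[
|E-E_i(\omega)|\le4e^{-\sqrt{R_1}}+e^{-N}\le e^{-s_0}.
\]
So $X_{\omega,E}\subset X^0_{\omega,E_i(\omega)}$, and (II) follows from \eqref{esand}.
\end{proof}

Fix $\omega$ as in Lemma \ref{ldouble}, and write $\langle n\rangle=1+|n|$. For large $|n|$, let $N$ be the largest power of two with $4N^D\le|n|$. Suppose that $E\in[0,1]$, $H\psi=E\psi$ and $|\psi(k)|\le\langle k\rangle^d$ for all $k$.

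In case (I), Lemma \ref{lpois} with $W=Q_{R_j}$ and $\Lambda=\Z^d$ gives
\begin{equation}\label{eI}
|\psi(n')|\le e^{-c_1R_1/5}\qquad\text{for all }|n'|\le R_1/2 .
\end{equation}
In case (II), put $M=\lfloor|n|/2\rfloor$. The cube $n+Q_M$ lies in the shell $N^D<|k|\le N^{2D}$, so it is $M$-good by Lemma \ref{lpaste}. Lemma \ref{lpois} then gives
\begin{equation}\label{eII}
|\psi(n)|\le e^{-c_1|n|/5}.
\end{equation}
The threshold on $|n|$ in this alternative does not depend on $E$ or $\psi$. If $\psi\ne0$, then \eqref{eI} fails for all large $N$, so \eqref{eII} holds for all large $|n|$. In particular, every eigenfunction decays as stated.

We now use the standard expansion in generalized eigenfunctions. Let $\mu_{nn'}$ be the matrix elements of the spectral measure of $H$, and put $\mu=\sum_n\langle n\rangle^{-2d}\mu_{nn}$. This is a finite measure, and $d\mu_{nn'}=\Psi_E(n,n')\,d\mu(E)$. For $\mu$-almost every $E$, the matrix $\Psi_E$ is nonzero and Hermitian, and
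\[
|\Psi_E(n,n')|\le\langle n\rangle^d\langle n'\rangle^d,\qquad(H-E)\Psi_E(\cdot,n')=0 .
\]
By the previous paragraph, the columns of $\Psi_E$ belong to $\ell^2(\Z^d)$. So $\mu$-almost every $E$ is an eigenvalue. There are only countably many eigenvalues, so $\mu$ is pure point. This proves (1).

For (2), let $|n'|\le R_1/2$. In case (II), apply \eqref{eII} to the column $\Psi_E(\cdot,n')$. In case (I), apply \eqref{eI} to the column $\Psi_E(\cdot,n)$. We obtain
\[
|e^{-itH}(n,n')|\le\int|\Psi_E(n,n')|\,d\mu\le C\langle n'\rangle^de^{-c_1|n|/5}+C\langle n\rangle^de^{-c_1R_1/5}.
\]
Since $R_1\ge N^\alpha$ and $|n|\le4(2N)^D$, statement (2) follows with $\vartheta=\alpha/(2D)$. \qed

\section{Proof of the results in Section \ref{sapp}}\label{sproofs}

\begin{proof}[Proof of Corollary \ref{cquad}]
The operator $\lambda^{-1}H$ has the form \eqref{eop} with $\iota=0$. Theorem \ref{tal} gives the eigenfunctions. For large $|n|$ it also gives
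\[
\sup_t|(e^{-itH}\psi)(n)|\le e^{-|n|^\vartheta}\|\psi\|_{\ell^1}+\sum_{|n'|>|n|^\vartheta}|\psi(n')| .
\]
The right side decays faster than every power of $|n|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cids}]
We use the normalization of Section \ref{smsa}. Let $E\in[0,1]$, $\delta=e^{-N}$ and $\psi=(H-E-i\delta)^{-1}\delta_0$. Then $\|\psi\|\le\delta^{-1}$ and $\|(H-E)\psi\|\le2$. If $x$ is $N$-good, Lemma \ref{lpois} gives
\[
\mu_{00}([E-\delta,E+\delta])\le2\delta|\psi(0)|\le8\delta e^{\sqrt N}+2e^{-c_1N/3}.
\]
Integrating in $x$ and using $P(N)$, we find that the density of states gives mass at most $2e^{-N^\zeta}$ to $[E-\delta,E+\delta]$. Now take $N=\lfloor\log(1/|E_1-E_2|)\rfloor$.
\end{proof}

\end{document}
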